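# Endpoint regularity of the roots of polynomials with Sobolev coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a continuous root of a monic complex polynomial of degree $n$ with $W^{n,1}$ coefficients has its derivative in weak $L^{n/(n-1)}$, with a scale-invariant bound. This answers two open problems of Parusiński and Rainer, under a weaker hypothesis than the one in which they were posed. For $W^{n+1,1}$ coefficients the roots lie in the Besov space $B^{1+1/n}_{1,\infty}$. We also obtain estimates for rougher coefficients, $SBV$ roots in several parameters under the optimal order of differentiability, and a Hölder modulus of continuity for the solution map. The exponents are sharp.

## 1. Introduction

Let $n\ge2$, $n'=n/(n-1)$, and
$$P=P_a=Z^n+\sum_{j=1}^n a_jZ^{n-j},$$
where the $a_j$ are complex-valued functions on a compact interval $I$. A *continuous root* is a continuous $\lambda:I\to\mathbb C$ with $P_{a(t)}(\lambda(t))=0$ for all $t$. If $a$ is continuous, then $P=\prod_j(Z-\lambda_j)$ for a system of continuous roots $\lambda_j$ [K, Ch. II, Theorem 5.2].

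### 1.1. Known results

Parusiński and Rainer [PR16] proved that there are $k(n)$ and $p(n)>1$ such that $C^{k(n)}$ coefficients give continuous roots in $W^{1,q}$ for $q<p(n)$, with uniform bounds. The best results obtained since then are, to my knowledge, the following. See also the recent summary [PR26, Theorem 1.1].

1. **One parameter.** If $a\in C^{n-1,1}$, then every continuous root lies in $W^{1,q}$ for all $q<n'$, with uniform bounds [PR18, Theorem 1]. Open Problem 1 of that paper asks for a scale-invariant estimate. Open Problem 2, repeated as [PR23, Open Problem 4.6], asks whether $\lambda'$ lies in weak $L^{n'}$. Both were known for radicals $Z^n=g$, by the work of Ghisi and Gobbino [GG].

2. **Several parameters.** On a bounded Lipschitz domain in $\mathbb R^m$, the roots can be parameterized by special functions of bounded variation if $a\in C^{k-1,1}$, for an unspecified $k=k(n,m)\ge\max(n,m)$ [PR20, Theorem 1.1]. That paper asks whether less differentiability suffices.

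3. **Stability.** The map from coefficients to roots is continuous from $C^n$ to $W^{1,q}$ for $q<n'$ [PR24]. In §1.1 of that paper it is left open whether convergence in $C^{n-1,1}$ suffices.

### 1.2. New results

We identify functions in $W^{k,1}(I)$ with their $C^{k-1}$ representatives. Note that $C^{k-1,1}(I)=W^{k,\infty}(I)\subsetneq W^{k,1}(I)$. For $k\ge2$ put
$$[f]_{k,I}=|I|\,\|f'\|_{L^\infty(I)}+|I|^{k-1}\|f^{(k)}\|_{L^1(I)},$$
$$R=\max_j\|a_j\|_{L^\infty(I)}^{1/j},\qquad N_k(P,I)=\max_j\big(R^{n-j}[a_j]_{k,I}\big)^{1/n}.$$
These quantities are invariant under affine changes of $t$. Multiplying all roots by $r>0$ multiplies $R$ and $N_k$ by $r$. On $I=[0,1]$ we have $N_k\le C\max_j\|a_j\|_{W^{k,1}}^{1/j}$.

On the weak Lebesgue space $L^{n',\infty}$ we use the standard equivalent norm
$$\|g\|_{n',\infty}=\sup_{|E|>0}|E|^{-1/n}\int_E|g|.$$
For $p\ge1$ and $h>0$, let
$$V_p(\lambda,I,h)=\sup\Big(\sum_l|\lambda(t_l)-\lambda(s_l)|^p\Big)^{1/p}.$$
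The supremum is over finite families of non-overlapping intervals $[s_l,t_l]\subset I$ of length at most $h$.

**Theorem 1.** *Let $\lambda$ be a continuous root of $P$ on $I$. The following hold with $C=C(n)$.*

**(a)** *If $a\in W^{n,1}(I)$, then $\lambda$ is absolutely continuous, and for every measurable $E\subset I$,*
$$\int_E|\lambda'|\le C\,N_n(P,I)\,\big(|E|/|I|\big)^{1/n}.$$
*That is, $\|\lambda'\|_{n',\infty}\le C|I|^{-1/n}N_n(P,I)$.*

**(b)** *If $a\in W^{n+1,1}(I)$ and $\lambda'$ is extended by zero to $\mathbb R$, then for $h>0$,*
$$\int_{\mathbb R}|\lambda'(t+h)-\lambda'(t)|\,dt\le C\,N_{n+1}(P,I)\,\min(1,h/|I|)^{1/n}.$$

**(c)** *If $a\in W^{k,1}(I)$ with $2\le k<n$, and $p=n/(k-1)$, then for $h>0$,*
$$V_p(\lambda,I,h)\le C\,N_k(P,I)\,\min(1,h/|I|)^{1/n}.$$

Part (a) solves Open Problems 1 and 2 of [PR18]. It improves both the hypothesis and the conclusion of the main theorem there. For $P=Z^n-g$ it gives
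$$\|\lambda'\|_{n',\infty}^n\le C\big(\|g'\|_\infty+|I|^{n-2}\|g^{(n)}\|_1\big),$$
which contains the Ghisi–Gobbino estimate for $n$-th roots.

Part (b) gives $\lambda\in B^{1+1/n}_{1,\infty}$, so the roots have more than one derivative. By the Besov embedding theorem,
$$\lambda\in W^{s,p}(I)\qquad\text{whenever } 1\le p<\infty \text{ and } 0\le s<\frac1n+\frac1p. \tag{1}$$
This range is exact, even for polynomial coefficients.

Part (c) covers coefficients that are too rough for the roots to have bounded variation in general. Since $\int_{I\cap(I-h)}|\lambda(t+h)-\lambda(t)|^p\,dt\le h\,V_p(\lambda,I,h)^p$, it gives $\lambda\in B^{k/n}_{n/(k-1),\infty}$.

**Theorem 2.** *Let $\Omega\subset\mathbb R^m$ be a bounded Lipschitz domain, let $a_j\in W^{n,1}(\Omega)\cap L^\infty(\Omega)$, and put $M=\max_j(\|a_j\|_{W^{n,1}}+\|a_j\|_\infty)^{1/j}$. The following hold with $C=C(n,\Omega)$.*

**(a)** *If $V\subset\Omega$ is open and $\lambda\in C^0(V)$ satisfies $P_a(\lambda)=0$ a.e., then $\lambda\in W^{1,1}(V)$ and $\|\nabla\lambda\|_{n',\infty}\le CM$.*

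**(b)** *There is $u\in SBV(\Omega,\mathbb C^n)$ with $P_a=\prod_j(Z-u_j)$ a.e. and*
$$|Du|(\Omega)+\|\nabla u\|_{n',\infty}\le CM.$$
*Here $\nabla u$ is the density of the absolutely continuous part of $Du$.*

Thus $n$ derivatives suffice for $SBV$ roots in every dimension. Unlike [PR20], we make no claim that the discontinuities lie on finitely many smooth hypersurfaces.

For $\omega$ in the unit circle $\mathbb T$, let $\mathcal S_\omega a(t)\in\mathbb R^n$ be the list of the numbers $\operatorname{Re}(\omega\lambda_j(t))$ in increasing order. Almgren's embedding of the space of unordered $n$-tuples consists, up to a constant factor, of finitely many such lists [PR24, §3]. So statements about the maps $\mathcal S_\omega$ are statements about the solution map of [PR24].

**Theorem 3.** *Let $I=[0,1]$.*

**(a)** *Let $1\le q<n'$ and $a^\nu\to a$ in $W^{n,1}$. If continuous roots $\lambda^\nu$ of $P_{a^\nu}$ converge uniformly to $\lambda$, they converge in $W^{1,q}$. Moreover, $\mathcal S_\omega:W^{n,1}\to W^{1,q}$ is continuous.*

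**(b)** *For $a,b$ in a bounded subset $\mathcal B$ of $W^{n+1,1}(I,\mathbb C^n)$,*
$$\|\mathcal S_\omega a-\mathcal S_\omega b\|_{W^{1,1}}\le C(n,\mathcal B)\,\|a-b\|_\infty^{1/(n(n+1))}.$$

Sharpness is shown in Section 8.

### 1.3. Method

As in [PR18], we apply the Tschirnhausen transformation, split the polynomial on adapted intervals, and induct on the degree. The new ingredient is a packing lemma (Lemma 5). It arranges these intervals into chains, each resembling the dyadic intervals around one model singularity $c_i|t-t_i|^{1/n}$, and it bounds the sequence $(c_i)$. On each interval the degree drops, so the exponent $1/n$ improves to $1/(n-1)$. This gain makes the sum along each chain geometric, and nothing is lost at the endpoint.

The use of monotonicity intervals in Lemma 5 is in the spirit of [CJS] and [GG]. The averaging in Section 6 adapts an idea of Dávila and Ignat [DI]; a related argument is used for radicals in [PR20]. We do not use the regularity theorems of [GG], [PR16], [PR18] or [PR20].

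## 2. Preliminaries

Intervals denoted $I,J,Q$ are compact and have positive length. Two intervals *overlap* if their interiors meet. Constants depend only on $n$ and $k$ unless stated otherwise. When $k$ is fixed, we write $[f]_J=[f]_{k,J}$. From the definition,
$$\operatorname{osc}_Jf\le[f]_J,\qquad\text{and}\qquad [f]_Q\le|Q|\,[f]_{[0,1]}\ \text{ for }Q\subset[0,1]. \tag{2}$$
We also use the classical bound $|\lambda|\le2\max_j|a_j|^{1/j}$ for the roots of $P_a$.

**Lemma 4.** *Let $k\ge2$ and $f,g,g_1,\dots,g_n\in W^{k,1}(J)$.*

1. *For $1\le l<k$ we have $|J|^l\|f^{(l)}\|_\infty\le C[f]_{k,J}$. In particular, $[f]_{l,J}\le C[f]_{k,J}$ for $2\le l\le k$.*
2. *$[fg]_J\le C(\|f\|_\infty[g]_J+\|g\|_\infty[f]_J)$.*
3. *Suppose $[g_j]_J\le\Theta\le1$ for all $j$. Let $\Phi$ be holomorphic near the range of $(g_1,\dots,g_n)$, with derivatives of order at most $k$ bounded by $C_0$ on that range. Then $[\Phi(g_1,\dots,g_n)]_J\le CC_0\Theta$.*

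*Proof.* We may take $J=[0,1]$.

(1) Let $T$ be the Taylor polynomial of $f'$ at $0$ of degree $k-2$. The derivatives of $f'-T$ of orders $0,\dots,k-2$ are bounded by $\|f^{(k)}\|_1$. Hence $\|T\|_\infty\le[f]_J$. Now use the equivalence of norms on polynomials of degree at most $k-2$.

(2) For $1\le l<k$, the Gagliardo–Nirenberg inequality [N] on $[0,1]$ states that
$$\|u^{(l)}\|_{k/l}\le C\|u\|_\infty^{1-l/k}\big(\|u\|_\infty+\|u^{(k)}\|_1\big)^{l/k}.$$
With $u=f-f(0)$ it gives $\|f^{(l)}\|_{k/l}\le C\|f\|_\infty^{1-l/k}[f]_J^{l/k}$. By Hölder's inequality,
$$\|f^{(l)}g^{(k-l)}\|_1\le C\big(\|f\|_\infty[g]_J\big)^{1-l/k}\big(\|g\|_\infty[f]_J\big)^{l/k}.$$
The Leibniz rule gives the claim.

(3) Each term of the first or $k$-th derivative of the composite is a derivative of $\Phi$ times a nonempty product of derivatives of the $g_j$. A derivative of order $k$ occurs only as the sole factor of such a product. Apply (1). ∎

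## 3. The packing lemma

A *chain* is a family of subintervals of $[0,1]$ that contains, for each integer $l\ge0$, at most one interval with length in $(2^{-l-1},2^{-l}]$. If $\mathcal C$ is a chain, $\beta>1/n$ and $h\ge0$, then
$$\sum_{Q\in\mathcal C}|Q|^{1/n}\min(1,h/|Q|)^\beta\le C(n,\beta)\,h^{1/n}. \tag{3}$$
Indeed, the terms with $|Q|\le h$ and the terms with $|Q|>h$ are each dominated by a geometric series.

**Lemma 5.** *Let $k\ge2$, $\gamma=1/(k-1)$, $K\ge1$ and $f\in W^{k,1}([0,1])$. Let $\mathcal F$ be a family of non-overlapping intervals $Q\subset[0,1]$ such that*
$$\|f\|_{L^\infty(Q)}\le K[f]_Q .$$
*Then $\mathcal F$ can be partitioned into chains $\mathcal C_i$, with weights $w_i\ge0$, such that*
$$[f]_Q\le w_i|Q|\quad(Q\in\mathcal C_i),\qquad \sum_iw_i^\gamma\le C(k,K)\,[f]_{[0,1]}^\gamma .$$

*Proof.* For each $Q$, one of the functions $g=\operatorname{Re}f$, $g=\operatorname{Im}f$ satisfies $[f]_Q\le2[g]_Q$. Splitting $\mathcal F$ in two and doubling $K$, we may assume that $f$ is real.

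Put $D_Q=\|f'\|_{L^\infty(Q)}$ and $\rho(Q)=|Q|^{k-2}\int_Q|f^{(k)}|$, so that
$$[f]_Q=|Q|\,\big(D_Q+\rho(Q)\big).$$
For non-overlapping intervals $J\subset[0,1]$, Hölder's inequality gives
$$\sum_J\rho(J)^\gamma=\sum_J|J|^{1-\gamma}\Big(\int_J|f^{(k)}|\Big)^\gamma\le[f]_{[0,1]}^\gamma. \tag{4}$$

*Step 1: monotonicity intervals.* For each component $G$ of $\{t\in[0,1]:f'(t)\ne0\}$, let $L_G=\sup_G|f'|$. We claim that
$$\sum_GL_G^\gamma\le2(k-1)[f]_{[0,1]}^\gamma. \tag{5}$$

Take finitely many components $G_1,\dots,G_r$, ordered from left to right. For $i\le r-k+1$, let $H_i$ be the closed convex hull of $G_i\cup\dots\cup G_{i+k-2}$. The right endpoints of these $k-1$ components are distinct zeros of $f'$ in $H_i$. By Rolle's theorem, each of $f',\dots,f^{(k-1)}$ vanishes somewhere in $H_i$. Repeated integration gives $L_{G_i}\le\rho(H_i)$.

The $H_i$ with $i$ in a fixed residue class modulo $k-1$ do not overlap, so (4) applies to each class. At most $k-1$ components remain, and each has $L_G\le[f]_{[0,1]}$. This proves (5).

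*Step 2: intervals with $D_Q\le2\rho(Q)$.* Make each such $Q\in\mathcal F$ a chain by itself, with weight $3\rho(Q)$. These weights satisfy the required bound by (4).

*Step 3: intervals with $D_Q>2\rho(Q)$.* Here $[f]_Q\le2D_Q|Q|$. There is an interval $Q'\subset Q$ of length $c|Q|$, with $c=c(k)>0$, which contains a maximum point of $|f'|$ on $Q$ and on which $|f'|\ge D_Q/2$. For $k=2$ take $Q'=Q$, since $\operatorname{osc}_Qf'\le\rho(Q)$. For $k\ge3$ use the bound $\|f''\|_{L^\infty(Q)}\le CD_Q/|Q|$ from Lemma 4(1).

The interval $Q'$ lies in one component $G$, and $0<D_Q\le L_G$. Assign $Q$ to the class $(G,\nu)$, where the integer $\nu\ge0$ is determined by
$$L/2<D_Q\le L,\qquad L=2^{-\nu}L_G .$$

Fix a class and a number $\ell=2^{-l}$, and consider the members of the class with $\ell/2<|Q|\le\ell$. Their images $f(Q')$ have three properties:

- they do not overlap, because $f$ is strictly monotone on $G$;
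- each has length at least $cL\ell/8$;
- each lies in $[-2KL\ell,\,2KL\ell]$, by the hypothesis of the lemma.

So there are at most $32K/c$ such members. The class $(G,\nu)$ can therefore be partitioned into at most $32K/c$ chains, and we give each of them the weight $2^{1-\nu}L_G$. Finally, (5) gives
$$\sum_G\sum_{\nu\ge0}(2^{1-\nu}L_G)^\gamma\le C[f]_{[0,1]}^\gamma .\qquad∎$$

## 4. Lowering the degree

**Proposition 6.** *Let $2\le k\le n+1$, $I=[0,1]$ and $a\in W^{k,1}(I)$, with $a_1=0$ and $R=1$. Let $\lambda$ be a continuous root, and put $N=N_k(P,I)$ and $U=\{t\in I:a(t)\ne0\}$.*

*Then $U$ is the union of a family $\mathcal Q$ of non-overlapping intervals, locally finite in $U$, and there are numbers $\sigma_Q\ge0$ with the following properties.*

**(D1)** *On each $Q\in\mathcal Q$, $\lambda$ is a root of a monic polynomial $P_Q$ of degree $n-1$, with coefficients in $W^{k,1}(Q)$ and $N_k(P_Q,Q)\le C\sigma_Q$.*

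**(D2)** *If $Q\in\mathcal Q$ and $Q\subset(0,1)$, then $|\lambda|\le C\sigma_Q$ on $Q$.*

**(D3)** *$\mathcal Q$ can be partitioned into chains $\mathcal C_i$, with numbers $c_i\ge0$, such that*
$$\sigma_Q\le c_i|Q|^{1/n}\quad(Q\in\mathcal C_i),\qquad\|(c_i)\|_{\ell^{n/(k-1)}}\le CN .$$

*Proof. Step 1: a uniform splitting radius.* Let
$$\mathcal K=\{z\in\mathbb C^n:z_1=0,\ \max_j|z_j|=1\}.$$
For $z\in\mathcal K$, the roots of $P_z$ sum to zero and are not all zero. So they are not all equal, and $P_z$ is a product of two coprime monic polynomials of positive degree. The Jacobian of the multiplication map is, up to sign, the resultant of the factors. By the inverse function theorem, the factorization extends holomorphically to a neighborhood of $z$, with coprime factors.

By compactness there is $\varepsilon=\varepsilon(n)\in(0,1]$ such that a factorization of this kind exists on the polydisc of radius $2\varepsilon$ about each point of $\mathcal K$. The roots are uniformly bounded there, hence so are the coefficients of the factors. By Cauchy's estimates, their derivatives of order at most $k$ are bounded by $C$ on the closed polydisc of radius $\varepsilon$.

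*Step 2: admissible intervals.* Put $\delta(t)=\max_j|a_j(t)|^{1/j}\le1$. For an interval $Q\subset U$ define
$$\delta_Q=\min_Q\delta,\qquad\Theta(Q)=\max_j\delta_Q^{-j}[a_j]_Q,\qquad\sigma_Q=\delta_Q\,\Theta(Q)^{1/n}.$$
The function $\Theta$ is monotone under inclusion and continuous in the endpoints of $Q$. It tends to $0$ as $Q$ shrinks to a point of $U$.

Call $Q$ *admissible* if $Q\subset U$ and $\Theta(Q)\le\varepsilon$. On an admissible $Q$, (2) gives
$$|a_j|\le2\delta_Q^j,\qquad\delta\le2\delta_Q,\qquad|\lambda|\le4\delta_Q. \tag{6}$$

We show that admissible intervals satisfy (D1). Put $\hat a_j=\delta_Q^{-j}a_j$. At a minimum point of $\delta$ on $Q$ we have $\hat a\in\mathcal K$. Also $[\hat a_j]_Q\le\Theta(Q)\le\varepsilon$. By Step 1, $P_{\hat a}$ splits on $Q$ into two factors that are coprime at every point. Since $Q$ is connected, $\lambda/\delta_Q$ is a root of the same factor throughout $Q$.

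By Lemma 4(3), the coefficients $b_j$ of this factor satisfy $|b_j|\le C$ and $[b_j]_Q\le C\Theta(Q)$. Multiply the factor by a power of $Z$ so that its degree is $n-1$. The resulting polynomial has
$$N_k\le C\,\Theta(Q)^{1/(n-1)}\le C\,\Theta(Q)^{1/n}.$$
Multiplying its roots by $\delta_Q$ gives $P_Q$.

*Step 3: the partition.* Choose a point $t_0$ in each component of $U$. Given $t_l\in U$ with $t_l<1$, let $t_{l+1}$ be the largest $t\le1$ for which $[t_l,t]$ is admissible. This maximum exists because $\Theta$ is continuous and, by (6), $\delta\ge\delta(t_l)/2$ on all these intervals. Either $t_{l+1}=1$ or $\Theta([t_l,t_{l+1}])=\varepsilon$.

The points $t_l$ cannot accumulate at a point of $U$, because $\Theta<\varepsilon$ on a small neighborhood of such a point. Proceed in the same way to the left of $t_0$. This gives a locally finite cover $\mathcal Q$ of $U$ by non-overlapping admissible intervals.

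Every $Q\in\mathcal Q$ contained in $(0,1)$ has $\Theta(Q)=\varepsilon$, so $\sigma_Q=\varepsilon^{1/n}\delta_Q$. Now (D2) follows from (6).

*Step 4: packing.* For each $Q\in\mathcal Q$ choose $j=j(Q)$ with $\Theta(Q)=\delta_Q^{-j}[a_j]_Q$. Since $\delta_Q\le1$,
$$\sigma_Q^n=\delta_Q^{n-j}[a_j]_Q\le[a_j]_Q. \tag{7}$$
Note also that $N^n=\max_j[a_j]_I$, because $R=1$.

At most two members of $\mathcal Q$ contain $0$ or $1$. By (7) and (2) they satisfy $\sigma_Q\le N|Q|^{1/n}$. Make each of them a chain by itself, with $c_i=N$.

Every other $Q$ has $[a_j]_Q=\varepsilon\delta_Q^j$ for $j=j(Q)$. By (6),
$$\|a_j\|_{L^\infty(Q)}\le(2/\varepsilon)[a_j]_Q.$$
For each $j$, apply Lemma 5 to $f=a_j$ and those intervals with $j(Q)=j$, and put $c_i=w_i^{1/n}$. Then (7) gives $\sigma_Q\le c_i|Q|^{1/n}$ on $\mathcal C_i$, and
$$\sum_ic_i^{n/(k-1)}=\sum_iw_i^{1/(k-1)}\le CN^{n/(k-1)}.\qquad∎$$

## 5. Proof of Theorem 1

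**Reduction.** Let $k=n$ in (a) and $k=n+1$ in (b). If $R=0$ there is nothing to prove. By scaling, we may assume $I=[0,1]$ and $R=1$. Write $N=N_k(P,I)$.

By Lemma 4(2), any fixed polynomial expression $F(a)$ satisfies $\|F(a)\|_\infty\le C_F$ and $[F(a)]_I\le C_FN^n$. Write
$$\lambda=(\lambda+a_1/n)+(-a_1/n).$$
The summands are continuous roots of $P(Z-a_1/n)$ and of $Z^n-(-a_1/n)^n$, respectively. Both polynomials have vanishing $Z^{n-1}$-coefficient, and both have $N_k\le CN$.

The left-hand sides in Theorem 1 are seminorms in $\lambda$. After scaling again, we may therefore assume that $a_1=0$ and $R=1$, so that Proposition 6 applies. Note that $\lambda=0$ outside $U$. In (b) and (c) it suffices to treat $h\le1$, since the left-hand sides are constant for $h\ge1$.

**Degree one.** We prove (a) and (b) by induction on $n$. For $n=1$ both estimates hold with $N_2(P,I)=[a_1]_{2,I}$ on the right. Indeed, $\lambda'=-a_1'$ is bounded by $[a_1]_{2,I}/|I|$, and its extension by zero has total variation at most $2[a_1]_{2,I}/|I|$.

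In the inductive steps we use that $N_l(P_Q,Q)\le C\sigma_Q$ for $2\le l\le k$, by (D1) and Lemma 4(1).

**Proof of (a).** By induction, $\lambda$ is absolutely continuous on each $Q\in\mathcal Q$, and for measurable $E\subset I$,
$$\int_{E\cap Q}|\lambda'|\le C\sigma_Q\big(|E\cap Q|/|Q|\big)^{1/(n-1)}.$$
Put $e_i=\sum_{Q\in\mathcal C_i}|E\cap Q|$, so that $\sum_ie_i\le|E|$. We apply (D3), then (3) with $\beta=1/(n-1)$, then Hölder's inequality:
$$\begin{aligned}\int_{E\cap U}|\lambda'|&\le C\sum_ic_i\sum_{Q\in\mathcal C_i}|Q|^{1/n}\min(1,e_i/|Q|)^{1/(n-1)}\\&\le C\sum_ic_i\,e_i^{1/n}\le C\|(c_i)\|_{\ell^{n'}}|E|^{1/n}\le CN|E|^{1/n}.\end{aligned}$$
The last step uses $n/(k-1)=n'$.

In particular, $\lambda$ is locally absolutely continuous on $U$ and $\lambda'\in L^1(U)$. For $s<t$ we have
$$|\lambda(t)-\lambda(s)|\le\int_{[s,t]\cap U}|\lambda'|.$$
This is clear if $[s,t]\subset U$. Otherwise it follows by comparing $\lambda(s)$ and $\lambda(t)$ with the value $0$ at the first and last points of $[s,t]\setminus U$, using continuity. So $\lambda$ is absolutely continuous on $I$. Its derivative vanishes a.e. on its zero set, hence a.e. outside $U$. This proves (a).

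**Proof of (b).** By (a), $\lambda'=\sum_Qg_Q$ in $L^1(\mathbb R)$, where $g_Q=\lambda'\mathbf 1_Q$. By induction,
$$\|g_Q(\cdot+h)-g_Q\|_{L^1(\mathbb R)}\le C\sigma_Q\min(1,h/|Q|)^{1/(n-1)}.$$
Now $n/(k-1)=1$. So (D3) and (3) give
$$\|\lambda'(\cdot+h)-\lambda'\|_{L^1(\mathbb R)}\le C\sum_ic_i\,h^{1/n}\le CNh^{1/n}.$$

**Proof of (c).** Fix $k$ and induct on $n\ge k+1$. Let $\beta$ be the midpoint of $(1/n,\,1/(n-1))$. We first claim that
$$V_p(\lambda,Q,h)\le C\sigma_Q\min(1,h/|Q|)^\beta\qquad(Q\in\mathcal Q). \tag{8}$$

If $n-1>k$, this follows from (D1) and the inductive hypothesis, since $V_p$ is nonincreasing in $p$.

If $n-1=k$, put $q=1/(1-\beta)$, so that $q<(n-1)/(n-2)<p$. Part (a) in degree $n-1$ gives $\|\lambda'\|_{L^q(Q)}\le C\sigma_Q|Q|^{-\beta}$. By Hölder's inequality,
$$V_p(\lambda,Q,h)\le V_q(\lambda,Q,h)\le\min(h,|Q|)^\beta\|\lambda'\|_{L^q(Q)},$$
and (8) follows.

Now let $[s,t]\subset I$. At most two members of $\mathcal Q$ overlap $[s,t]$ and contain $s$ or $t$. Each point of $(s,t)$ outside these members is either a zero of $\lambda$ or lies in a member $Q\subset(s,t)$, to which (D2) applies. Hence, by continuity of $\lambda$,
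$$|\lambda(t)-\lambda(s)|^p\le C\sum_{Q\text{ overlapping }[s,t]}\big(\operatorname{osc}_{Q\cap[s,t]}\lambda\big)^p+C\sum_{Q\subset(s,t)}\sigma_Q^p .$$
Sum this over non-overlapping intervals $[s,t]$ of length at most $h$. Using (8), (D3), (3) and the inclusion $\ell^1\subset\ell^p$ on each chain, we get
$$\begin{aligned}V_p(\lambda,I,h)^p&\le C\sum_QV_p(\lambda,Q,h)^p+C\sum_{|Q|\le h}\sigma_Q^p\\&\le C\sum_Q\big(\sigma_Q\min(1,h/|Q|)^\beta\big)^p\le C\sum_ic_i^p\,h^{p/n}\le CN^ph^{p/n}.\qquad∎\end{aligned}$$

## 6. Several parameters

For $\omega\in\mathbb T$ and $z\in\mathbb C^n$, let $T_\omega z$ be the rearrangement of $z$ for which the pairs $(\operatorname{Re}\omega z_j,\operatorname{Im}\omega z_j)$ are in lexicographic order. It depends only on the unordered tuple. Let $d\omega$ be normalized arc length on $\mathbb T$. The maps $T_\omega$ are discontinuous, but they are Lipschitz on average.

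**Lemma 7.** *For $z,w\in\mathbb C^n$,*
$$\int_{\mathbb T}|T_\omega z-T_\omega w|_\infty\,d\omega\le n^2|z-w|_\infty.$$

*Proof.* Let $\eta=|z-w|_\infty$. Call a pair $j<l$ *close for $\omega$* if $|\operatorname{Re}\omega(z_j-z_l)|\le2\eta$.

Fix $\omega$, and renumber $z$ and $w$ simultaneously so that $T_\omega z=z$. Cut $\{1,\dots,n\}$ into blocks at every $j$ with $\operatorname{Re}\omega(z_{j+1}-z_j)>2\eta$. A permutation that sorts $w$ preserves each block, and consecutive indices within a block form close pairs. Therefore
$$|T_\omega z-T_\omega w|_\infty\le\eta+\sum_{j<l\text{ close for }\omega}|z_j-z_l|.$$
This inequality does not depend on the numbering.

If $z_j\ne z_l$, the set of $\omega$ for which the pair is close has measure at most $2\eta/|z_j-z_l|$, because $\frac2\pi\arcsin x\le x$ on $[0,1]$. So the integral is at most $\eta+n(n-1)\eta\le n^2\eta$. ∎

**Proof of Theorem 2.** By scaling the roots, assume $M=1$. Stein's extension operator is bounded on both $W^{n,1}$ and $L^\infty$ [S, Ch. VI, Theorem 5]. After extending to a cube and rescaling, we may assume $\Omega=(0,1)^m$ and $M\le C$.

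Write $x=(t,y)$ with $t=x_1$. The other coordinate directions are treated identically. For a.e. $y$,
$$A(y)=\sum_j\|a_j(\cdot,y)\|_{W^{n,1}(0,1)}<\infty,\qquad\|a(\cdot,y)\|_\infty\le C,$$
and $\int A\,dy\le C$. For such $y$, choose a continuous system of roots $\mu^y=(\mu_1^y,\dots,\mu_n^y)$ for the continuous representative of $a(\cdot,y)$. Put $g^y=\sum_j|(\mu_j^y)'|$.

Let $E\subset\Omega$ be measurable, with sections $E^y$. By Theorem 1(a),
$$\int_{E^y}g^y\,dt\le CA(y)^{1/n}|E^y|^{1/n}. \tag{9}$$
Since $2/n\le1$, Hölder's inequality gives
$$\int A(y)^{1/n}|E^y|^{1/n}\,dy\le C|E|^{1/n}. \tag{10}$$

(a) For a.e. $y$, the function $\lambda(\cdot,y)$ is a continuous root on the section $V^y$. By Theorem 1(a) it is locally absolutely continuous there. Its derivative equals $(\mu_j^y)'$ a.e. on the set where $\lambda(\cdot,y)=\mu_j^y$. Hence $|\partial_1\lambda(\cdot,y)|\le g^y$ a.e. on $V^y$.

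By (9) and (10), $\|\partial_1\lambda\|_{n',\infty}\le C$. Since $\lambda$ is bounded, the characterization of $W^{1,1}$ by absolute continuity on lines completes the proof.

(b) Let $u^\omega(x)$ be the result of applying $T_\omega$ to the roots of $P_{a(x)}$. It is a Borel function of $(\omega,a(x))$, so it is jointly measurable, and it is essentially bounded. For a.e. $y$, Lemma 7 and (9) give
$$\int_{\mathbb T}\int_0^{1-h}|u^\omega(t+h,y)-u^\omega(t,y)|_\infty\,dt\,d\omega\le n^2h\int_0^1g^y\,dt\le ChA(y)^{1/n}.$$
Integrate in $y$, sum over the coordinate directions $\mathbf e_l$, and apply Fatou's lemma along $h=1/\nu$. We find an $\omega$ such that $u=u^\omega$ satisfies
$$\liminf_{\nu\to\infty}\ \nu\sum_{l=1}^m\int_{\Omega\cap(\Omega-\mathbf e_l/\nu)}|u(x+\mathbf e_l/\nu)-u(x)|_\infty\,dx\le C.$$
Hence $u\in BV(\Omega,\mathbb C^n)$ and $|Du|(\Omega)\le C$.

We now use two standard facts about $BV$ functions.

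- The absolutely continuous and Cantor parts of the derivative vanish on the set where the approximate limit of the function is zero [AFP, Proposition 3.92].
- Almost every one-dimensional section is $BV$. The absolutely continuous and Cantor parts of a partial derivative are obtained by integrating those of the sections [AFP, §3.11].

For a.e. $y$, each component $v$ of $u(\cdot,y)$ is $BV$ and satisfies $\prod_j(v-\mu_j^y)=0$ a.e. Its approximate limit satisfies this equation at every point outside the countable jump set. Apply the first fact to each $v-\mu_j^y$. Since the $\mu_j^y$ are absolutely continuous, $Dv$ has no Cantor part and $|v'|\le g^y$ a.e.

By the second fact, $u\in SBV$, and (9) and (10) give $\|\nabla u\|_{n',\infty}\le C$. ∎

## 7. Proof of Theorem 3

**(a)** By Theorem 1(a), the derivatives $(\lambda^\nu)'$ are bounded in $L^{n',\infty}$. So they are uniformly integrable, and by interpolation it suffices to prove $(\lambda^\nu)'\to\lambda'$ in $L^1$.

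We induct on the degree; degree one is trivial. The Tschirnhausen transformation is continuous on the Banach algebra $W^{n,1}(I)$, so we may assume $a_1^\nu=a_1=0$. Let $F=\{t:a(t)=0\}$.

*Outside $F$.* Each point of $I\setminus F$ has an interval neighborhood $J$ on which $P_a$, and $P_{a^\nu}$ for large $\nu$, split into two coprime factors of lower degree. As in Step 1 of Proposition 6, the factors are given by fixed holomorphic functions of the coefficients. By the chain rule they converge in $W^{n,1}(J)$.

On $J$, $\lambda$ is a root of one factor and nowhere a root of the other. By uniform convergence, $\lambda^\nu$ is a root of the corresponding factor for large $\nu$. By induction, $(\lambda^\nu)'\to\lambda'$ in $L^1(J)$. Uniform integrability then gives convergence in $L^1(I\setminus F)$.

*On $F$.* We have $\lambda'=0$ and $a'=\dots=a^{(n)}=0$ a.e. on $F$. Partition $I$ into intervals of equal length. Let $\mathcal J$ consist of those that meet $F$ in positive measure, and let $W$ be their union. Each $J\in\mathcal J$ contains a common zero of $a',\dots,a^{(n-1)}$, so
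$$[a_j]_{n,J}\le2|J|^{n-1}\int_J|a_j^{(n)}|.$$
Apply Theorem 1(a) to $P_{a^\nu}$ on each $J\in\mathcal J$, and let $\nu\to\infty$. With $C$ depending only on $n$ and $\|a\|_\infty$,
$$\limsup_\nu\int_F|(\lambda^\nu)'|\le C\sum_{J\in\mathcal J}|J|^{1-1/n}\Big(\int_J|a^{(n)}|\Big)^{1/n}\le C\Big(\int_{W\setminus F}|a^{(n)}|\Big)^{1/n}.$$
Since $F$ is compact, $|W\setminus F|\to0$ as the mesh tends to zero. This proves the first assertion.

For the second, choose continuous systems of roots of $P_{a^\nu}$. They are uniformly bounded and, by Theorem 1(a), uniformly $1/n$-Hölder. So every subsequence has a further subsequence along which they converge uniformly to a system of roots of $P_a$. By the first assertion they converge in $W^{1,q}$. Sorting real functions is a finite composition of the operations $\max$ and $\min$, which are continuous on $W^{1,q}$. Hence $\mathcal S_\omega a^\nu\to\mathcal S_\omega a$ in $W^{1,q}$.

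**(b)** Constants may now depend on $\mathcal B$. We use two published facts.

- The map $f\mapsto|f|$ is bounded on the real-valued functions in $B^s_{1,\infty}(\mathbb R)$ for $0<s<2$ [BM], [O].
- On bounded subsets of $\mathbb C^n$, the unordered roots are a $1/n$-Hölder function of the coefficients, in the optimal matching distance. This is Ostrowski's theorem; see [PR24, Lemma 6.4].

Extend each root in a continuous system to a continuous function on $\mathbb R$ that is affine on $[-1,0]$ and $[1,2]$ and zero outside $[-1,2]$. By Theorem 1(b), these extensions are bounded in $B^{1+1/n}_{1,\infty}(\mathbb R)$. By the first fact, so are their sorted real parts.

Put $v=\mathcal S_\omega a-\mathcal S_\omega b$ and $\eta=\|a-b\|_\infty$; we may assume $\eta>0$. Sorting is $1$-Lipschitz in the maximum norm. Together with the second fact, this gives
$$\|v\|_\infty\le C\eta^{1/n},\qquad\int_0^{1-s}|v'(t+s)-v'(t)|\,dt\le Cs^{1/n}\quad(0<s<1).$$
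For $0<h\le1/2$ and a.e. $t\le1/2$,
$$v'(t)=\frac{v(t+h)-v(t)}h-\frac1h\int_0^h\big(v'(t+s)-v'(t)\big)\,ds .$$
A symmetric formula holds for $t\ge1/2$. Hence $\|v'\|_1\le C(\eta^{1/n}/h+h^{1/n})$. Take $h=\frac12\min(1,\eta)^{1/(n+1)}$. ∎

## 8. Sharpness

**The target spaces.** The polynomial $Z^n-t$ on $[0,1]$ has the root $\lambda=t^{1/n}$, with $\lambda'=t^{-1/n'}/n$. Every rearrangement-invariant function space containing $\lambda'$ contains $L^{n',\infty}$. So the space in Theorem 1(a) is the smallest possible one of this kind.

By homogeneity, the second difference of $\lambda$ with step $h\le1/3$ has $L^p(0,h)$-norm $c\,h^{1/n+1/p}$, with $c>0$. Thus $\lambda\notin B^{1/n+1/p}_{p,r}$ for every $r<\infty$. So neither the order nor the third index of the Besov spaces in (b) and (c) can be improved, and the range (1) is exact.

**The order of differentiability.** For $s>0$ and large $\tau$, consider
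$$Z^n-\tau^{-s}e^{\mathrm in\tau t},\qquad\lambda(t)=\tau^{-s/n}e^{\mathrm i\tau t},\qquad t\in[0,1].$$
The coefficients are bounded in the Hölder space $C^s$. Take $E=[0,1]$ in (a), and $h=1/\tau$ in (b) and (c). Let $k$ be the order of differentiability assumed in the respective part. In each case the left-hand side, divided by $|E|^{1/n}$ or $h^{1/n}$, is at least $c\,\tau^{(k-s)/n}$. So none of the three estimates follows from a $C^s$ bound with $s<k$.

By [GG, Example 4.4], there is a function $g\ge0$, of class $C^{n-1,\alpha}$ for all $\alpha<1$, such that $g^{1/n}\notin BV$. Every root of $Z^n-g(x_1)$ has modulus $g(x_1)^{1/n}$, so no root is $BV$. Thus the order $n$ in Theorem 2 is also optimal.

**The Hölder exponent.** Compare the oscillating family above with the polynomial $Z^n$. The coefficients differ by $\tau^{-s}$ in the supremum norm. The images under $\mathcal S_\omega$ differ by at least $c\,\tau^{1-s/n}$ in $W^{1,1}$. For $s=n+1$, this shows that the exponent $1/(n(n+1))$ in Theorem 3(b) is sharp. For $s=n$, it shows that no estimate of this form holds on bounded subsets of $C^n$.
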